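\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{thmi}{Theorem}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sht}{Sht}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\tr}{tr}
\newcommand{\RHom}{R\mathrm{Hom}}
\newcommand{\RGc}{R\Gamma_{\mathrm c}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\sE}{\mathscr{E}}

\begin{document}

\title{Young diagrams and Kottwitz conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the whole $\ell$-adic cohomology of the basic moduli spaces of mixed characteristic local shtukas for all inner forms of $\GL_n$ and the cocharacter $(1,0,\ldots,0)$. The result gives each degree, both group actions and the Weil action with its monodromy. It is a sum over Young diagrams with two empty cores. The hooks account for the discrete parameters. The other diagrams give representations which are non-elliptic for both groups and whose parameters have repeated constituents. As an application, we decide exactly when the Kottwitz formula holds for these spaces.
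\end{abstract}

\section*{Introduction}

The Kottwitz conjecture describes the part of the cohomology of a basic local Shimura variety which belongs to a discrete L-parameter (\cite[Conjecture 7.4]{RV}). For inner forms of $\GL_n$, it is known for irreducible parameters by \cite{ALB} and \cite{Han}. For the other discrete parameters, Hansen--Kaletha--Weinstein \cite{HKW} prove it without the Weil action and modulo non-elliptic representations. Imai \cite[Theorem 2]{Ima} treats the exact statement for the inner forms of $\GL_3$ and minuscule cocharacters. For unramified groups, there are results on Euler characteristics in \cite{Shin} and \cite{BM}. As far as we know, the cohomology groups themselves have been determined in full only for the Lubin--Tate and Drinfeld towers, by Boyer \cite{Boy} and Dat \cite{Dat}.

In this paper, we pass from $\GL_3$ to all inner forms of $\GL_n$, and from the discrete parameters to the whole cohomology.

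Let $F$ be a $p$-adic field with uniformizer $\varpi$ and Weil group $W$. Let $\sE_{n,k}$ be the semistable bundle of rank $n$ and degree $k$ on the Fargues--Fontaine curve, and let $G_{n,k}$ be its automorphism group. Every inner form of $\GL_n(F)$ is of this form. We put $G=G_{n,k}$ and $G'=G_{n,k+1}$. Let $\Sht$ be the moduli space of injections $\sE_{n,k}\to\sE_{n,k+1}$ with cokernel supported at the leg. These are the basic moduli spaces of local shtukas for $\mu=(1,0,\ldots,0)$. Up to central twists and duality, they include all the spaces with non-central $\mu$ in \cite[Theorem 2]{Ima}. The cases $k=0,-1$ are the Lubin--Tate and Drinfeld towers.

We put $\Lambda=\overline{\mathbb Q}_\ell$ with $\ell\neq p$. Let $\RGc(\Sht)$ be the compactly supported cohomology with coefficients in $\Lambda[n-1](\frac{n-1}{2})$, so that the middle degree is $0$. For $\omega\in\Lambda^\times$, let $H^j_\omega$ be the largest quotient of its $j$-th cohomology on which $\varpi\in G'$ acts by $\omega$.

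Let $\sigma$ be an irreducible representation of $W$ whose dimension divides $n$. We put
\[
 N=n/\dim\sigma,\qquad d=N/\gcd(N,k),\qquad d'=N/\gcd(N,k+1).
\]
For a partition $\lambda$ of $N$ with Frobenius coordinates $(a_1,\ldots,a_c\mid b_1,\ldots,b_c)$, we put $U=\{-b_j-1\}_j$, $V=\{a_j\}_j$ and $c(\lambda)=c$. We call $(\sigma,\lambda)$ \emph{admissible} if the $d$-core and the $d'$-core of $\lambda$ are empty. This means that $U$ and $V$ agree as multisets modulo $d$, and also modulo $d'$. To an admissible pair we attach the following data.
\begin{itemize}
\item A parameter $\varphi_{\sigma,\lambda}=\bigoplus_i\sigma(-i)^{\oplus c_i}$, where $c_i$ is the number of boxes of $\lambda$ of content $i$ (column minus row).
\item Irreducible representations $\pi_{\sigma,\lambda}$ of $G$ and $\pi'_{\sigma,\lambda}$ of $G'$ with this parameter. Each $u\in U$ is congruent modulo $d$ to exactly one $v\in V$ (see \S\ref{sec:stair}). Cut each of the sets $\{u+1,\ldots,v\}$ into intervals $I$ of length $d$, and take the supercuspidal representations with parameters $\bigoplus_{i\in I}\sigma(-i)$. Order them by increasing distance of $I$ from $0$. Then $\pi_{\sigma,\lambda}$ is the unique irreducible subrepresentation of their product. We define $\pi'_{\sigma,\lambda}$ in the same way using $d'$.
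\item A degree $e(\lambda)=-1+\sum_{i\geq0}f(i)\,c_{-i}$, where
\[
 f(i)=\#\Bigl\{y\in\bZ \Bigm| \tfrac{ik}{N}\leq y\leq\tfrac{i(k+1)}{N}\Bigr\}
 +\#\Bigl\{y\in\bZ \Bigm| \tfrac{ik}{N}<y<\tfrac{i(k+1)}{N}\Bigr\}.
\]
\end{itemize}
If $0\notin V$, let $\lambda^+$ be the partition given by $U-1$ and $V-1$.

\begin{thmi}\label{thmi:main}
For all $n$, $k$, $\omega$ and $j$, the Weil--Deligne representation attached to $H^j_\omega$ is Frobenius semisimple. Its underlying representation of $G\times G'\times W$ is
\[
 \bigoplus_{(\sigma,\lambda)}\pi_{\sigma,\lambda}^\vee\boxtimes\pi'_{\sigma,\lambda}\boxtimes\sigma ,
\]
where the sum is over the admissible pairs such that $e(\lambda)=j$ and $\varpi$ acts on $\pi_{\sigma,\lambda}$ by $\omega$. The monodromy operator maps the summand $(\sigma(-1),\lambda^+)$ isomorphically onto the summand $(\sigma,\lambda)$ whenever $e(\lambda^+)=e(\lambda)$. It kills all the other summands.
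\end{thmi}

If $G$ or $G'$ is split, only hooks are admissible and we get back Boyer's formula. The first case with other diagrams is $n=6$, $k=2$, $\dim\sigma=1$:
\[
\begin{array}{c|cccccccc}
\lambda&(6)&(5,1)&(4,1^2)&(3,1^3)&(2,1^4)&(1^6)&(3,3)&(2,2,2)\\ \hline
e(\lambda)&0&0&1&2&3&5&1&2
\end{array}
\]
The multiplicity $c(\lambda)$ of $\sigma$ in $\varphi_{\sigma,\lambda}$ is unbounded, since the $d\times d'$ rectangle is admissible if $N=dd'$. If $c(\lambda)\geq2$, then both $\pi_{\sigma,\lambda}$ and $\pi'_{\sigma,\lambda}$ are induced from proper parabolic subgroups. The next theorem shows that these summands cancel in the Euler characteristics studied in the works above. We put $\cR(\pi)=\RHom_G(\RGc(\Sht),\pi)$, taking $G'$-smooth vectors.

\begin{thmi}\label{thmi:RHom}
For every irreducible smooth representation $\pi$ of $G$, we have
\[
 \sum_j\bigl[H^j(\cR(\pi^\vee))\bigr]t^j=
 \sum_{(\sigma,\lambda)}t^{\delta(\pi,\pi_{\sigma,\lambda})-e(\lambda)}(1+t)^{c(\lambda)-1}
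 \bigl[\pi'^{\vee}_{\sigma,\lambda}\boxtimes\sigma^\vee\bigr].
\]
The sum is over the admissible pairs such that $\varphi_{\sigma,\lambda}$ is the semisimple parameter of $\pi$, and $\delta$ is the number of differing signs defined in \S\ref{sec:rep}.
\end{thmi}

\begin{thmi}\label{thmi:Kot}
Let $\phi$ be a discrete $\ell$-adic L-parameter with $N$ irreducible constituents. Let $\pi$ and $\pi'$ be the corresponding representations of $G$ and $G'$.
\begin{enumerate}
\item The class of $\cR(\pi)$ in the Grothendieck group is $[\pi'\boxtimes\phi]$ if and only if $\gcd(N,k+1)=1$, that is, $\pi'$ is supercuspidal.
\item We have $\bigoplus_jH^j(\cR(\pi))\simeq\pi'\boxtimes\phi$ as representations of $G'\times W$ if and only if $N$ divides $k$.
\end{enumerate}
\end{thmi}

This decides \cite[Conjectures 7.2 and 7.3]{Ima} for our $\mu$. For $n=3$, it agrees with \cite[Theorem 2]{Ima} if $\phi$ is irreducible or $G$ is split. In the remaining case the formula there has to be amended, as one can also see directly. If $G$ comes from a division algebra, $\cR(1)$ is dual to the compactly supported cohomology of an open subset of $\mathbb P^2$. The top degree gives a non-zero direct summand on which $W$ acts by a character, and $\pi'\boxtimes\phi$ has no such summand.

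For the proof, we attach a sheaf on the moduli of bundles to each path in the plane. A parameter which occurs for both $G$ and $G'$ gives a periodic staircase. One period fits into a strip of height one. This allows us to move all the sheaves involved to the trivial bundle by a single autoequivalence, where the geometric lemma applies. For other cocharacters the staircase need not fit into such a strip, and we do not determine their cohomology. We do not treat non-basic spaces either.

The use of line bundles in the spectral action of \cite{FS} goes back to \cite{ALB} and \cite{Ngu}. That elliptic representations should differ by such twists is suggested by the categorical local Langlands conjecture (cf.\ \cite{Bei}, \cite{HM}), which we do not assume. The filtration in Lemma \ref{lem:Hecke} is a standard tool (cf.\ \cite[IX.7]{FS}, \cite{Ham}). The triangles in Proposition \ref{prop:tri} are analogues of relations in the shuffle algebra of \cite{Neg}. The theorems of Boyer and Dat are an input to our proof.

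In \S\ref{sec:rep}, we prove three lemmas on $p$-adic groups. In \S\ref{sec:sheaf}, we introduce the twist functors, and in \S\ref{sec:path} the sheaves attached to paths. In \S\ref{sec:stair}, we construct the staircase. In \S\ref{sec:coh}, we find which representations can occur in the cohomology. We prove Theorem \ref{thmi:main} in \S\ref{sec:formula}, and the other two theorems in \S\ref{sec:Kot}.

\subsection*{Notation}
We fix an isomorphism $\Lambda\simeq\mathbb C$. Parabolic induction $\times$ and Jacquet modules are normalized and refer to upper triangular parabolic subgroups. A \emph{parameter} is a semisimplified L-parameter, and $|\cdot|$ corresponds to $\Lambda(1)$. For integers $u<v$, we put $(u,v]=\{u+1,\ldots,v\}$. If the total cohomology of a complex $K$ has finite length, we put $P(K)=\sum_j\operatorname{length}(H^j(K))\,t^j$.

\section{Representations with regular support}\label{sec:rep}

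Let $\sigma$ be an irreducible representation of $W$ of dimension $r$, and put $\sigma_i=\sigma(-i)$. We recall some facts from \cite{Zel}, \cite{DKV} and \cite{Tad}. Let $d\geq1$ and $a$ be coprime integers. For an interval $I$ of length $d$, the group $G_{rd,a}$ has exactly one irreducible representation $\rho_a(I)$ with parameter $\bigoplus_{i\in I}\sigma_i$. It is supercuspidal. Every supercuspidal representation of a group $G_{n,k}$ is of this form for some $\sigma$.

Let $I_1,\ldots,I_m$ be distinct intervals of length $d$. A \emph{joint} is an integer $x$ such that $(x-d,x]$ and $(x,x+d]$ are both among them. The irreducible representations with supercuspidal support $\{\rho_a(I_j)\}_j$ are indexed by the choices $\epsilon$ of a sign at each joint. The minimal Jacquet module of $\pi(\epsilon)$ is the multiplicity-free sum of the orderings in which $(x-d,x]$ precedes $(x,x+d]$ exactly when $\epsilon(x)=+$. For each such ordering, $\pi(\epsilon)$ is the unique irreducible subrepresentation of the product. It is in the discrete series if and only if there are $m-1$ joints and all signs are $+$.

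Divide the intervals into two sets with exactly one joint $x$ between them. Let $\pi_1$ and $\pi_2$ be irreducible with these supports, where $(x-d,x]$ belongs to $\pi_1$. Then we have non-split exact sequences
\begin{equation}\label{eq:ses}
 0\to\pi^+\to\pi_1\times\pi_2\to\pi^-\to0,\qquad
 0\to\pi^-\to\pi_2\times\pi_1\to\pi^+\to0,
\end{equation}
where $\pi^\pm$ has the signs of $\pi_1$ and $\pi_2$, and the sign $\pm$ at $x$.

Let $\delta(\pi(\epsilon),\pi(\epsilon'))$ be the number of joints where $\epsilon\neq\epsilon'$. The next lemma is well known for elliptic representations of $\GL_n(F)$ (\cite[\S2.1]{Dat}).

\begin{lem}\label{lem:Ext}
If there are $m-c$ joints, then $P(\RHom(\pi(\epsilon),\pi(\epsilon')))=t^\delta(1+t)^c$. If the action of $\varpi$ is fixed, the polynomial is $t^\delta(1+t)^{c-1}$.
\end{lem}
\begin{proof}
The two polynomials differ by the factor $1+t$, so we fix the action of $\varpi$. Suppose that $\epsilon(x)\neq\epsilon'(x)$. Take the sequence \eqref{eq:ses} with quotient $\pi(\epsilon)$. By second adjointness, $\RHom$ from its middle term to $\pi(\epsilon')$ vanishes. Hence changing $\epsilon(x)$ divides the polynomial by $t$. So we may assume $\epsilon=\epsilon'$, and then $c=1$ by Frobenius reciprocity. The polynomial for $(-\epsilon,\epsilon)$ is $t^{m-1}$ times that for $(\epsilon,\epsilon)$, and has degree at most $m-1$ by \cite[III.3]{SS}. Hence the latter is $1$.
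\end{proof}

A \emph{ribbon} on $I=(u,v]$ is an irreducible representation $\alpha$ of $\GL_{r(v-u)}(F)$ with parameter $\bigoplus_{i\in I}\sigma_i$. It is given by signs $\epsilon_\alpha(x)=\pm1$ for $u<x<v$. We put $\epsilon_\alpha(u)=\epsilon_\alpha(v)=0$. A map $g$ from $I$ to $\bZ$ is \emph{$\alpha$-monotone} if $\epsilon_\alpha(x)(g(x+1)-g(x))\geq0$ for $u<x<v$. For $S\subset I$, let $\alpha|_S$ be the product of the ribbons with the signs of $\alpha$ on the maximal intervals in $S$. The Jacquet modules of $\alpha$ are the sums of the representations $\alpha|_{g^{-1}(1)}\otimes\alpha|_{g^{-1}(2)}\otimes\cdots$, over the $\alpha$-monotone maps $g$ with fibers of given sizes.

\begin{lem}\label{lem:comm}
Let $\alpha$ and $\beta$ be ribbons. Assume that $\epsilon_\alpha\geq\epsilon_\beta$ wherever both are defined, and that they are never both zero. Then $\alpha\times\beta\simeq\beta\times\alpha$.
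\end{lem}
\begin{proof}
We put $\alpha_s=\alpha|\det|^s$. The standard intertwining operator $\alpha_s\times\beta\to\beta\times\alpha_s$ corresponds to the projection of the Jacquet module onto its open cell term $\beta\otimes\alpha_s$. It is therefore holomorphic at $s=0$, unless another term in the geometric lemma has the supercuspidal support of $\beta\otimes\alpha$. Such a term is given by a non-empty set $S$ which is the first fiber of an $\alpha$-monotone map and the last fiber of a $\beta$-monotone map. For a maximal interval $(x,x']$ in $S$, we would have
\[
 \epsilon_\alpha(x)\leq0\leq\epsilon_\beta(x),\qquad\epsilon_\alpha(x')\geq0\geq\epsilon_\beta(x').
\]
The assumption excludes this, also after exchanging $\alpha$ and $\beta$. So the operators in both directions are holomorphic at $0$.

Their composite is a scalar function, which is the product of the corresponding functions for the pairs $(\sigma_i,\sigma_{i'})$ in the two supports (\cite[IV.3]{Wal}). Such a factor has order $-2$ at $s=0$ if $i=i'$, order $1$ if $|i-i'|=1$, and order $0$ otherwise (\cite{Sha}). Let the two intervals be $(u,v]$ and $(u',v']$. The total order is $-\langle e_u-e_v,e_{u'}-e_{v'}\rangle$ for an orthonormal basis $(e_x)$. It vanishes because the four ends are distinct.
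\end{proof}

Let $\alpha_1,\ldots,\alpha_m$ and $\beta_1,\ldots,\beta_{m'}$ be ribbons on intervals $I_\xi$ and $I'_\eta$. A \emph{matching} is a family of bijections $\psi_i\colon\{\xi\mid i\in I_\xi\}\to\{\eta\mid i\in I'_\eta\}$ for $i\in\bZ$, such that each $i\mapsto\psi_i(\xi)$ is $\alpha_\xi$-monotone and each $i\mapsto\psi_i^{-1}(\eta)$ is $\beta_\eta$-monotone.

\begin{lem}\label{lem:match}
Assume that there is exactly one matching, and put $S_{\xi\eta}=\{i\mid\psi_i(\xi)=\eta\}$. Then
\[
 \RHom(\beta_{m'}\times\cdots\times\beta_1,\ \alpha_1\times\cdots\times\alpha_m)\simeq
 \bigotimes_{\xi,\eta}\RHom(\beta_\eta|_{S_{\xi\eta}},\alpha_\xi|_{S_{\xi\eta}}).
\]
\end{lem}
\begin{proof}
By Frobenius reciprocity and the geometric lemma, the left hand side has a filtration with graded pieces
$\bigotimes_\xi\RHom(\beta_{m'}|_{S_{\xi m'}}\times\cdots\times\beta_1|_{S_{\xi1}},\alpha_\xi)$.
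Here $(S_{\xi\eta})_\xi$ runs through the families of fibers of $\beta_\eta$-monotone maps. By second adjointness and comparison of supercuspidal supports, the $\xi$-th factor vanishes unless $(S_{\xi\eta})_\eta$ is the family of fibers of an $\alpha_\xi$-monotone map. In that case it is the stated tensor product over $\eta$.
\end{proof}

\section{Sheaves on the moduli of bundles}\label{sec:sheaf}

Let $\Bun_n$ be the stack of rank $n$ bundles on the Fargues--Fontaine curve. A \emph{sheaf} is an object of $D_{\mathrm{lis}}(\Bun_n,\Lambda)$. For the six operations with these coefficients we use the $\ell$-adic realization of the formalism of \cite{Sch}; see also \cite{HM}. A sheaf on the degree $k$ component has \emph{slope} $k/n$. We write $A^\circ$ for the restriction of $A$ to the semistable locus. We view representations of $G_{n,k}$ as sheaves by extension by zero, so that $\RHom(\pi,A)=\RHom(\pi,A^\circ)$.

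\subsection{Twist functors}\label{ssec:twist}

Let $T$ and $T^\vee$ be the Hecke operators for the standard representation and its dual. Our convention is that $T$ raises the degree by one. The parameters defined by excursion operators agree with the usual ones for all $G_{n,k}$, by \cite[Theorem 1.0.3]{HKW}.

We say that a sheaf has \emph{finite length} if the sum of the cohomology of all its stalks has finite length. Let $\cD_\varphi$ be the category of finite length sheaves on which the maximal ideal of the parameter $\varphi$ in the excursion algebra acts nilpotently. It is stable under Hecke operators by \cite[Theorem IX.2.2]{FS}.

Complete the stack of L-parameters along the locus with semisimplification $\varphi$. The objects of $\cD_\varphi$ are supported on this locus. So vector bundles on the completion act on $\cD_\varphi$ through the spectral action \cite[Theorem X.1.1]{FS}. Let $\cV$ be the universal representation. Its Frobenius semisimplified Weil--Deligne representation gives
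\[
 \cV=\bigoplus_\tau\tau\otimes\cV_\tau,\qquad\cN\colon\cV_{\tau(-1)}\to\cV_\tau,
\]
where $\tau$ is irreducible and the rank of $\cV_\tau$ is the multiplicity of $\tau$ in $\varphi$. Let $E_\tau$ and $D_\tau$ be the actions of $\cV_\tau$ and $\det\cV_\tau$. Then $T=\bigoplus_\tau\tau\otimes E_\tau$. The \emph{twist functors} $D_\tau$ are autoequivalences of $\cD_\varphi$ which commute with each other, with all $E_{\tau'}$ and with $\cN$.

On each infinitesimal neighborhood, $\Lambda[W]$ acts on $\cV$ through a finite-dimensional algebra. Hence, on any finite collection of objects, $\cN$ and a projector from $T$ onto one copy of $E_\tau$ are given by elements of $\Lambda[W]$.

\subsection{Eisenstein series}

Let $\mathfrak p$ and $\mathfrak q$ send an exact sequence $0\to\sE_1\to\sE\to\sE_2\to0$ of bundles to $\sE$ and $(\sE_1,\sE_2)$. For sheaves $A$ and $B$ in ranks $n_1,n_2$ and degrees $k_1,k_2$, we put
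\[
 A\times B=\mathfrak p_!\mathfrak q^*\bigl(A|\det|^{n_2/2}\boxtimes B|\det|^{-n_1/2}\bigr)[n_1k_2-n_2k_1].
\]
This is the normalized Eisenstein series (\cite{HHS}, \cite{HM}), and it is associative. The following properties come from base change and the Harder--Narasimhan filtration.
\begin{itemize}
\item[(E1)] If $A$ has larger slope than $B$, then $(A\times B)^\circ=0$.
\item[(E2)] If the slopes are equal, then $(A\times B)^\circ$ is the parabolic induction $A^\circ\times B^\circ$. If moreover $A$ and $B$ are representations, then so is $A\times B$.
\item[(E3)] The extension by zero of an irreducible representation from an unstable stratum is a shift of a product $A\times B$. Here $A$ is an irreducible representation, $B$ is an irreducible representation on some stratum, and $A$ has larger slope than $B$.
\end{itemize}

\begin{lem}\label{lem:Hecke}
Let $A\in\cD_{\varphi_1}$ and $B\in\cD_{\varphi_2}$, and assume that $A\times B$ has finite length. Then $A\times B\in\cD_{\varphi_1\oplus\varphi_2}$, and the following hold.
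\begin{enumerate}
\item $T(A\times B)$ has a $W$-equivariant filtration with graded pieces $TA\times B$ and $A\times TB$. The same holds for $T^\vee$. It also holds for the functors $E_\tau$, compatibly with $\cN$.
\item $D_\tau^{\pm1}(A\times B)\simeq D_\tau^{\pm1}A\times D_\tau^{\pm1}B$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $V$ be a representation of $\GL_n^I$ for a finite set $I$. By base change, $T_V(A\times B)$ is a direct image with compact support from the stack of modifications $\sE\dashrightarrow\sE'$ with a rank $n_1$ subbundle of $\sE$. Stratify this stack by the degree of the corresponding subbundle of $\sE'$. The disjoint union of the strata is the Hecke stack of the parabolic subgroup (\cite[VI.3]{FS}). Integrating the Satake sheaf along the semi-infinite orbits gives its constant term. This is the Satake sheaf of the restriction of $V$ to the Levi subgroup $M$, up to a shift and a Tate twist (\cite[Proposition VI.9.6 and IX.7]{FS}). These are cancelled by the normalization of $\times$. Thus $T_V(A\times B)$ has a finite $W^I$-equivariant filtration, functorial in $V$ and compatible with fusion, whose associated graded is the Eisenstein series of $T_{V|_M}(A\boxtimes B)$.

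Applying this to the excursion operators gives the first claim. The standard representation and its dual give (1), since $E_\tau$ and $\cN$ are given by elements of $\Lambda[W]$. For (2), let $b$ be the multiplicity of $\tau$ in $\varphi_1\oplus\varphi_2$. Take $b$ legs with the standard representation at each. Apply the projector onto $E_\tau$ at each leg, and the antisymmetrizer. We obtain a filtration of $D_\tau(A\times B)$ with graded pieces $(\bigwedge^{b_1}E_\tau)A\times(\bigwedge^{b-b_1}E_\tau)B$. All of them vanish except $D_\tau A\times D_\tau B$. The dual representation gives the claim for $D_\tau^{-1}$.
\end{proof}

\section{Sheaves attached to paths}\label{sec:path}

We fix $\sigma$ and write $E_i=E_{\sigma_i}$ and $D^\chi=\prod_iD_{\sigma_i}^{\chi_i}$. A \emph{path} is the graph of a continuous function $\gamma\colon[u,v]\to\mathbb R$ which meets $\bZ^2$ exactly at its two ends. Let $\mathrm{St}$ be the ribbon on $(u,v]$ with all signs $+$. We put
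\[
 \cL(\gamma)=D^\chi\,\mathrm{St},\qquad\chi_i=\lfloor\gamma(i)\rfloor-\lfloor\gamma(i-1)\rfloor .
\]
This sheaf is in rank $r(v-u)$ and degree $\gamma(v)-\gamma(u)$. For $i\in(u,v]$, the functor $E_i=D_{\sigma_i}$ raises the path by one in the columns $x\geq i$.

\begin{lem}\label{lem:cusp}
Let $\rho=\rho_a((u,v])$ and $d=v-u$. Let $\chi\in\bZ^{(u,v]}$ have sum $a$, and assume that its sum $\chi(J)$ over each subinterval $J$ exceeds $|J|a/d-1$. Then $D^{-\chi}\rho$ is a shift of the ribbon whose sign at $x$ is $+$ exactly when $\chi((u,x])<(x-u)a/d$.
\end{lem}
\begin{proof}
The sheaf $L=D^{-\chi}\rho$ has slope $0$. Suppose that its support contains an unstable stratum, and take one which is closed in the support. Then $\RHom(L,A\times B)\neq0$ for some $A\times B$ as in (E3). The parameter of $A$ is $\bigoplus_{i\in S}\sigma_i$ for some $S\subset(u,v]$. The supercuspidal support of $A$ cuts $S$ into intervals, and each of them carries a positive degree. Hence $D^\chi A$ has degree greater than $|S|a/d$. Then $\RHom(\rho,D^\chi A\times D^\chi B)=0$ by (E1), which contradicts Lemma \ref{lem:Hecke}.

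So $L$ is a complex of representations of $\GL_{rd}(F)$. Suppose that a constituent has sign $+$ at $x$. By Frobenius reciprocity, $\RHom(L,\alpha\times\beta)\neq0$ for some ribbons $\alpha$ on $(u,x]$ and $\beta$ on $(x,v]$. Applying $D^\chi$ and (E1) gives $\chi((u,x])\leq(x-u)a/d$. The sign $-$ gives the opposite inequality, and equality is impossible. Thus all constituents are isomorphic to the stated ribbon.

It follows that there is a non-zero map from the top cohomology of $L$ to its bottom cohomology which factors through this ribbon. But $L$, like $\rho$, has only scalar endomorphisms and no self-extensions of negative degree. Hence $L$ is a shift of the ribbon.
\end{proof}

\begin{prop}\label{prop:tri}
Let $\gamma^+$ and $\gamma^-$ be paths which differ only by passing just above and just below a lattice point $z$ in column $x$. Let $\gamma'$ and $\gamma''$ be the left and right parts of the curve which passes through $z$ instead. Then we have distinguished triangles
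\begin{align*}
 &\cL(\gamma^-)\to\cL(\gamma^+)\to\cL(\gamma')\times\cL(\gamma'')\to,\\
 &\cL(\gamma^+)[-2]\to\cL(\gamma^-)\to\cL(\gamma'')\times\cL(\gamma')[-1]\to .
\end{align*}
If we write $\cL(\gamma^+)=E_xL$ and $\cL(\gamma^-)=E_{x+1}L$, we may take $\cN$ as the first map of the first triangle.
\end{prop}
\begin{proof}
By twisting and Lemma \ref{lem:Hecke}, it suffices to treat one pair of paths for given $u<x<v$. Let $\rho=\rho_{-1}((u,v])$. By Lemma \ref{lem:cusp}, $E_i\rho$ is a shift of the ribbon $\alpha_i$ with signs $-$ in the columns $<i$ and $+$ in the others. Now $T\rho$ is the $\rho$-part of the cohomology of the Drinfeld tower. By Boyer's theorem (\cite{Boy}, \cite[Th\'eor\`eme 4.1.2]{Dat}), it lies in the degrees $0,\ldots,v-u-1$, with Frobenius weights increasing by $2$ in each degree. Hence $E_i\rho=\alpha_i[u+1-i]$.

In particular $E_{u+1}\rho=\mathrm{St}$. So $E_i\rho=\cL(\gamma_i)$, where $\gamma_i$ goes from $(u,0)$ to $(v,0)$ and passes just below the axis in the columns $<i$ and just above it in the others. Take $\gamma^+=\gamma_x$ and $\gamma^-=\gamma_{x+1}$. Then $\gamma'$ and $\gamma''$ are paths of the same kind, and the triangles are rotations of \eqref{eq:ses}.

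By \cite[Th\'eor\`eme A]{Dat}, the cohomology complex of the tower realizes the L-parameter of a discrete series representation with its monodromy. So $\cN^{v-u-1}\neq0$ on $T\rho$, and $\cN\colon E_{x+1}\rho\to E_x\rho$ is non-zero. The space of such maps is a line by Lemma \ref{lem:Ext}.
\end{proof}

\begin{prop}\label{prop:straight}
Let $a\geq0$ and $d\geq1$ be coprime.
\begin{enumerate}
\item Let $\gamma$ be the segment from $(u,0)$ to $(u+d,a)$, and put $\rho=\rho_a((u,u+d])$. Then $\rho\simeq\cL(\gamma)[s(\rho)]$ for an even integer $s(\rho)$. This integer vanishes if $a=0$, and is unchanged if $a$ is replaced by $a+rd$.
\item Take a segment of slope $a/d$ between two lattice points, and let $\rho_1,\ldots,\rho_m$ correspond to its primitive pieces. Let $\gamma$ be obtained by pushing it slightly up or down at each interior lattice point, according to signs $\epsilon$. Then
$\pi(\epsilon)\simeq\cL(\gamma)[\#\epsilon^{-1}(-)+\sum_js(\rho_j)]$.
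\end{enumerate}
\end{prop}
\begin{proof}
(1) The integer $s(\rho)$ exists by Lemma \ref{lem:cusp}, and is $0$ for $a=0$ by definition. The action of $\det\cV$ is $\prod_iD_{\sigma_i}^r$. It is also the translation by $\cO(1)$. This gives the periodicity.

Let $\gamma_1$ be a path with the same ends as $\gamma$. We move it to $\gamma$ across one lattice point at a time. None of these points lies on $\gamma$, so in each step one of the two products in Proposition \ref{prop:tri} satisfies (E1). Hence $\cL(\gamma_1)^\circ$ is an even shift of $\cL(\gamma)$. The sheaf $T^a\,\mathrm{St}$ is a sum of $(rd)^a$ such sheaves, so $(T^a\,\mathrm{St})^\circ$ has class $(-1)^{s(\rho)}(rd)^a[\rho]$. By \cite[Theorem 1.0.2]{HKW}, this class is $(rd)^a[\rho]$ up to a class whose character vanishes on the elliptic regular elements. So $s(\rho)$ is even.

(2) We use induction on $m$, and choose a joint. Let $L^\pm$ be the right hand sides for the two signs at this joint. By Proposition \ref{prop:tri} and induction, we have triangles
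\[
 L^+\to\pi_1\times\pi_2\to L^-\to,\qquad L^-\to\pi_2\times\pi_1\to L^+\to .
\]
The stalks of $L^\pm$ on unstable strata are bounded and $2$-periodic, hence zero. We also have $H^j(L^\pm)\simeq H^{j+1}(L^\mp)$ for $j\neq-1,0$. So $L^\pm$ are non-zero representations in degree $0$, and $L^\pm\simeq\pi^\pm$ by \eqref{eq:ses}.
\end{proof}

We will see in \S\ref{sec:formula} that $s(\rho)=0$.

\section{Staircases}\label{sec:stair}

From now on we fix $n$ and $k$. Twisting by $\cO(1)$, we may assume $k\geq0$. We call a parameter \emph{common} if it belongs to an irreducible representation of $G$ and to one of $G'$.

Let $\sigma$ be a constituent of a common parameter $\varphi$. Let $n_1$ be the total dimension of the constituents of the form $\sigma_i$. The supercuspidal supports show that $n_1k/n$ and $n_1(k+1)/n$ are integers. Hence $n_1=n$. We put $N=n/r$ and write $k/N=a/d$ and $(k+1)/N=a'/d'$ in lowest terms. The integers $m=N/d$ and $m'=N/d'$ divide $k$ and $k+1$, so they are coprime. The two supercuspidal supports consist of $m$ representations $\rho_a(I)$ and of $m'$ representations $\rho_{a'}(I')$. They are determined by $\varphi$.

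\begin{lem}\label{lem:stair}
There is a broken line with vertices in $\bZ^2$ and period $(0,1)$, such that one period consists of $m$ steps $-(d,a)$ lying over the intervals $I$ and $m'$ steps $(d',a')$ lying over the intervals $I'$. The $m+m'$ vertices in a period lie in distinct columns.
\end{lem}
\begin{proof}
Draw an arrow $v\to u$ for each $I=(u,v]$ and an arrow $u\to v$ for each $I'=(u,v]$. The two families cover each integer equally often. So each integer has as many incoming as outgoing arrows, and there is a directed cycle without repeated vertices. If it has $m_1$ and $m_1'$ arrows of the two kinds, then $m_1d=m_1'd'$, that is, $m_1m'=m_1'm$. Hence it uses all the arrows. We lift it to the plane, noting that $m'(d',a')-m(d,a)=(0,1)$.
\end{proof}

We call this line the \emph{staircase}. The \emph{height} $h(x,y)=y-xk/N$ is constant on the steps of the first kind, which we call \emph{flat}. It increases along the others, which we call \emph{rising}. A \emph{run} is a maximal sequence of consecutive steps of one kind. We number the runs $\ldots,X_1,Y_1,X_2,Y_2,\ldots$, where $X_j$ is flat and $Y_j$ is rising. Let $c$ be such that $X_{j+c}=X_j+(0,1)$. If $X_j$ lies over $[u_j,v_j]$, then $Y_j$ lies over $[u_j,v_{j+1}]$ and climbs from the height of $X_j$ to that of $X_{j+1}$. The joints of the two supports are the columns of the interior vertices of the runs.

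The heights of $X_1,\ldots,X_c$ are distinct modulo $1$. Hence $u_1,\ldots,u_c$ are distinct modulo $d$. Using $y-x(k+1)/N$, we see that they are also distinct modulo $d'$. The multiplicity of $\sigma_i$ in $\varphi$ is
\[
 \#\{1\leq j\leq c\mid u_j<i\}-\#\{1\leq j\leq c\mid v_j<i\}.
\]
Therefore $\varphi=\varphi_{\sigma,\lambda}$ for an admissible pair if and only if $u_j<0\leq v_j$ for all $j$. In this case $U=\{u_j\}$, $V=\{v_j\}$ and $c=c(\lambda)$. Conversely, $\varphi_{\sigma,\lambda}$ is common for every admissible pair, as we see by pairing $U$ with $V$ modulo $d$ and modulo $d'$. So the definitions in the introduction make sense. The representations $\pi_{\sigma,\lambda}$ and $\pi'_{\sigma,\lambda}$ have the sign $+$ at the joints $x\geq0$ and $-$ at the joints $x<0$.

An ordering of the flat steps, or of the rising steps, of a period is \emph{outward} if it occurs in the Jacquet module of $\pi_{\sigma,\lambda}$, or of $\pi'_{\sigma,\lambda}$. This means that each run starts with the step whose interval contains $0$, and proceeds away from it on both sides. The reverse of such an ordering is \emph{inward}.

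\section{Cohomology of moduli of local shtukas}\label{sec:coh}

The group $\varpi^\bZ$ translates the valuation of the determinant on $\Sht$. So the $H^j_\omega$ are the cohomology groups of $\cC=\RGc(\Sht)\otimes^{\mathbb L}_{\Lambda[\varpi^{\bZ}]}\omega$. If $\varpi$ acts by $\omega$ on representations $\pi$ of $G$ and $\pi'$ of $G'$, then
\begin{equation}\label{eq:HeckeSht}
 \cC\otimes\pi\simeq(T\pi)^\circ,\qquad\pi'^\vee\otimes\cC\simeq(T^\vee\pi'^\vee)^\circ .
\end{equation}
Here $\otimes$ includes taking derived coinvariants under $G/\varpi^\bZ$, or under $G'/\varpi^\bZ$. Moreover, the invariants of $H^j_\omega$ under a compact open subgroup of $G'$ are finitely generated over $G$. See \cite[IX.3]{FS} and \cite[\S3]{Ima} for these facts. Excursion operators commute with $T$. Hence they act on $H^j_\omega$ in the same way through the Bernstein center of $G'$ and, after taking contragredients, through that of $G$.

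The next lemma misses the vanishing below the middle degree expected in \cite{Han} by one, but it suffices for us.

\begin{lem}\label{lem:van}
We have $H^j_\omega=0$ for $j<-1$.
\end{lem}
\begin{proof}
We have $\sE_{n,k}^\vee\otimes\sE_{n,k+1}\simeq\cO(1/n)^{\oplus n}$. Its space of sections over $\mathbb C_p^\flat$ is a perfectoid open polydisc of dimension $n$ by \cite[Proposition II.2.5]{FS}. The determinant maps it to the perfectoid open disc of sections of $\cO(1)$. The space $\Sht$ is the preimage of the $F^\times$-torsor of non-zero sections vanishing at the leg.

Let $Z$ be the intersection of a closed polydisc with the preimage of a compact open subset of this torsor. A fiber of $Z$ over this profinite set is a decreasing intersection of rational subsets of the closed polydisc. These are perfections of affinoids of dimension $n$. Their $\mathbb F_\ell$-cohomology vanishes above degree $n$ by \cite[Theorem 7.3]{BhM} and \cite[\S3.2]{Hub}. Hence the same holds for $Z$, and for $Z/G_0$ if $G_0\subset G$ is an open pro-$p$ subgroup stabilizing $Z$. Now $Z/G_0$ is a smooth quasi-compact rigid space of dimension $n-1$. By Poincar\'e duality, $H^i_{\mathrm c}(Z/G_0,\Lambda)=0$ for $i<n-2$. We pass to the direct limit over $Z$ and $G_0$.
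\end{proof}

Suppose that a point of the Bernstein variety of $G$ lies in the support of the cohomology of $\cC$. By Nakayama's lemma in the top degree, $\cC\otimes\pi\neq0$ for an irreducible $\pi$ such that $\pi^\vee$ lies over this point. By \eqref{eq:HeckeSht}, the parameter of $\pi$ is common. By Lemma \ref{lem:stair}, each Bernstein component contains only finitely many common parameters with given $\omega$. With the finite generation above, this shows that $\cC$ is a direct sum of complexes $\cC_\varphi$ with cohomology of finite length, indexed by the common parameters. As in \S\ref{ssec:twist}, the Weil action gives a decomposition
\[
 \cC_\varphi=\bigoplus_\sigma\sigma\otimes K(\varphi,\sigma).
\]
We have $K(\varphi,\sigma)\otimes\pi\simeq(E_\sigma\pi)^\circ$ for $\pi\in\cD_\varphi$ as in \eqref{eq:HeckeSht}.

\begin{lem}\label{lem:supp}
If $K=K(\varphi,\sigma)$ is non-zero, then $\varphi=\varphi_{\sigma,\lambda}$ for an admissible pair, and all constituents of the cohomology of $K$ are isomorphic to $\pi_{\sigma,\lambda}^\vee\boxtimes\pi'_{\sigma,\lambda}$.
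\end{lem}
\begin{proof}
Let $\pi^\vee\boxtimes\pi'$ be a constituent. Let $\rho_1\otimes\cdots\otimes\rho_m$ occur in the Jacquet module of $\pi$, and put $Q=\rho_m\times\cdots\times\rho_2$. The dual of $K\otimes(Q\times\rho_1)$ is $\RHom(Q\times\rho_1,K^\vee)$, which is non-zero by second adjointness. On the other hand, Lemma \ref{lem:Hecke} and (E1) give
\begin{equation}\label{eq:last}
 (E_\sigma(Q\times\rho_1))^\circ\simeq(Q\times E_\sigma\rho_1)^\circ .
\end{equation}
So the interval of $\rho_1$ contains $0$. In each flat run, at least one step can come first in an ordering of $\pi$, and at most one step has an interval containing $0$. Hence $u_j<0\leq v_j$ for all $j$, and $\pi=\pi_{\sigma,\lambda}$.

Similarly, let $\rho'_1\otimes\cdots\otimes\rho'_{m'}$ occur in the Jacquet module of $\pi'$, and put $Q'=\rho'_2\times\cdots\times\rho'_{m'}$. Then $(\rho'_1\times Q')^\vee\otimes K\neq0$ by Frobenius reciprocity. By \eqref{eq:HeckeSht}, Lemma \ref{lem:Hecke} and (E1), this is the multiplicity space of $\sigma$ in $(T^\vee\rho_1'^{\vee}\times Q'^\vee)^\circ$. So the interval of $\rho'_1$ contains $0$, and $\pi'=\pi'_{\sigma,\lambda}$.
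\end{proof}

For an admissible pair, we put $K_{\sigma,\lambda}=K(\varphi_{\sigma,\lambda},\sigma)$, where $\omega$ is the scalar by which $\varpi$ acts on $\pi_{\sigma,\lambda}$.

\begin{lem}\label{lem:Koszul}
Let $\Pi$ and $\Pi'$ be the products of the supercuspidal supports of $\pi_{\sigma,\lambda}$ and $\pi'_{\sigma,\lambda}$ in inward orderings. For $e\in\bZ$, the following are equivalent:
\begin{enumerate}
\item $P(K_{\sigma,\lambda})=t^e$.
\item $P((E_0\Pi)^\circ)=t^e(1+t^{-1})^{m-1}$.
\item $P(\RHom(\Pi',E_0\Pi))=t^e(1+t^{-1})^{m-1}(1+t)^{m'}$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $M$ and $M'$ be the Levi subgroups from which $\Pi$ and $\Pi'$ are induced. Let $R$ be the completed local ring at $1$ of the variety of unramified characters of $M/\varpi^\bZ\times M'/\varpi^\bZ$, and let $\mathfrak m$ be its maximal ideal. By adjunction, the complexes in (2) and (3) are computed by a Jacquet module of $K_{\sigma,\lambda}$ for $M\times M'$. Let $J$ be the multiplicity space of its generalized isotypic part for the inducing data. It is a complex of $R$-modules. By Lemma \ref{lem:supp} and the choice of orderings, each constituent of $K_{\sigma,\lambda}$ contributes one dimension, so $P(J)=P(K_{\sigma,\lambda})$. The polynomials in (2) and (3) are those of Koszul complexes of $J$ for elements of $\mathfrak m$, placed in the degrees $[1-m,0]$ and $[1-m,m']$.

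It suffices to show that $\mathfrak m$ kills $H^*(J)$. Indeed, then (1) implies (2) and (3). Conversely, the lowest and the highest cohomology of $J$ then survive at the two ends of each Koszul complex, so (2) or (3) implies (1).

A tangent vector of $R$ assigns a number $g_\xi$ to each step $\xi$ of a period, with sum zero over the flat steps and over the rising steps. For $w\in W$, the two actions of the excursion operator $\tr w$ agree. Their difference is an element of $\mathfrak m$ which kills $H^*(J)$. Up to a constant, its differential is
\[
 \log|w|\sum_i\Bigl(\sum_{\xi\ \mathrm{flat},\ i\in\xi}g_\xi-\sum_{\xi\ \mathrm{rising},\ i\in\xi}g_\xi\Bigr)\tr\sigma_i(w).
\]
Suppose that all these differentials vanish at $(g_\xi)$. Let $w$ run through the powers of a Frobenius power which acts on $\sigma$ by a scalar. Then we see that each bracket vanishes. Compare $i=x$ with $i=x+1$, where $x$ is the column of a vertex. By Lemma \ref{lem:stair}, the two steps which meet at this vertex have the same $g_\xi$. So all $g_\xi$ are equal, and hence zero. Therefore these elements generate $\mathfrak m$.
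\end{proof}

\section{Formula on cohomology}\label{sec:formula}

Let $(\sigma,\lambda)$ be admissible. Let $S$ and $S'$ be the sums of the integers $s(\rho)$ over the supercuspidal supports of $\pi_{\sigma,\lambda}$ and $\pi'_{\sigma,\lambda}$.

\begin{prop}\label{prop:key}
We have $P(K_{\sigma,\lambda})=t^{e(\lambda)+S'-S}$. If $\lambda^+$ is defined and $e(\lambda^+)=e(\lambda)$, then $\cN\colon K_{\sigma_1,\lambda^+}\to K_{\sigma,\lambda}$ is an isomorphism.
\end{prop}
\begin{proof}
The runs $X_j$ and $Y_j$ have the same left end, in column $u_j$. So $f(x-u_j)$ counts the lattice points in column $x$ between them, with weight $2$ strictly between them and weight $1$ on them. In these terms,
\begin{equation}\label{eq:e}
 e(\lambda)=c-1+\sum_{j=1}^c\ \sum_{u_j<x<0}f(x-u_j),\qquad
 e(\lambda^+)-e(\lambda)=\sum_{j=1}^cf(-u_j).
\end{equation}

\emph{Step 1. Reduction to ribbons.}
Among the flat steps whose interval contains $0$, let $\xi_0$ be one whose right end lies in the smallest column $x_0\geq0$. We number the runs so that $\xi_0\subset X_1$, and add a constant to $h$ so that $h(X_1)=0$. Let $z_x$ be the lattice point in column $x$ with $h\in[0,1)$ if $x<0$, and with $h\in(0,1]$ if $x\geq0$. Consider the part of the staircase from the left end $z_{x_0-d}$ of $\xi_0$ to the right end $z_{x_0}$ of $\xi_0+(0,1)$. It contains one translate of every other step, and we use these translates. All its vertices are among the points $z_x$.

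For $x_0-d<i\leq x_0$, we have $E_i\cL(\xi_0)=\cL(\theta_i)$. Here $\theta_i$ goes from $z_{x_0-d}$ to $z_{x_0}$, and passes just below $z_x$ for $x<i$ and just above $z_x$ for $x\geq i$.

Let $\zeta_i$ be the second coordinate of $z_i-z_{i-1}$. Let $\gamma$ be a path with ends among the $z_x$ which passes each intermediate $z_x$ at vertical distance less than $1$. The $\theta_i$ and all our steps except $\xi_0$ are such paths. Proposition \ref{prop:straight} with $a=0$ gives
\begin{equation}\label{eq:flat}
 D^{-\zeta}\cL(\gamma)\simeq\alpha_\gamma[-n_\gamma].
\end{equation}
Here $\alpha_\gamma$ is the ribbon with sign $+$ or $-$ at $x$ according as $\gamma$ passes above or below $z_x$, and $n_\gamma$ is the number of signs $-$. By Lemma \ref{lem:Hecke}, $D^{-\zeta}$ turns products of these sheaves into shifted products of ribbons.

We order the flat steps by decreasing height, and inward at equal height, with $\xi_0$ last. This is an inward ordering. Let $\Pi$ be the corresponding product, and let $Q$ be the product of the $\cL(\xi)$ for $\xi\neq\xi_0$ in this order. As in \eqref{eq:last}, we have
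\begin{equation}\label{eq:Phi}
 (E_i\Pi)^\circ\simeq\Phi_i[S],\qquad\Phi_i=(Q\times\cL(\theta_i))^\circ,
\end{equation}
compatibly with $\cN$. We now use induction on $x_0$.

\emph{Step 2. The case $x_0=0$.}
We number the flat steps in the above order, and replace $\xi_0$ by $\theta_0$, which we regard as part of $X_1$. It passes below all the intermediate $z_x$, as $\xi_0$ does. We number the rising steps by going through $Y_1,\ldots,Y_c$, outward in each run. Let $\Pi'$ be the product in the reverse order. By \eqref{eq:flat} and \eqref{eq:Phi}, $\RHom(\Pi',E_0\Pi)$ is a shift of the complex in Lemma \ref{lem:match}. We claim that the only matching pairs
\[
 X_j\ \text{with}\ Y_j\ \text{for}\ i\leq0,\qquad X_{j+1}\ \text{with}\ Y_j\ \text{for}\ i\geq1\qquad(1\leq j\leq c).
\]

Suppose that a matching has this form at $i=x<0$, and consider the flat runs present at $i=x+1$. Those passing above $z_x$ have the largest indices $j$, those passing below have the smallest, and at most one contains $z_x$. By monotonicity, the index of the partner of a run above $z_x$ cannot decrease. Starting from the top, we see that these runs keep their partners. In the same way, so do the runs below $z_x$. This determines the partner of the remaining run. So the matching has the stated form for all $i\leq0$. For $i\geq1$, we argue from right to left with the rising runs. When we go to the left, the height of the partner cannot decrease for a rising run above $z_x$, and cannot increase for one below $z_x$. So again all partners are kept.

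Conversely, we check monotonicity in the columns where a step changes its partner.
\begin{itemize}
\item At a joint $x<0$ of $Y_j$, the run $X_j$ is below $z_x$, and the number of its partner decreases. At a joint $x<0$ of $X_j$, the run $Y_j$ is above, and the number of its partner increases.
\item At a joint $x>0$ of $Y_j$, the run $X_{j+1}$ is above, and the number of its partner increases. At a joint $x>0$ of $X_{j+1}$, the run $Y_j$ is below, and the number of its partner decreases.
\item Since $h(z_0)=1$, all steps crossing column $0$ are below $z_0$. The partner of $X_j$ changes from $Y_j$ to $Y_{j-1}$, and that of $Y_j$ from $X_j$ to $X_{j+1}$. Both numbers decrease.
\end{itemize}
This proves the claim.

The non-empty sets $S_{\xi\eta}$ are intervals. There are $m+m'-c$ columns which are joints or of the form $v_j$, and $0$ is one of them. In column $0$, $c$ intervals end. In each of the others, one interval ends. So there are $m+m'-1$ intervals. By Lemmas \ref{lem:Ext} and \ref{lem:match},
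\[
 P(\RHom(\Pi',E_0\Pi))=t^{\kappa+S'-S}(1+t)^{m+m'-1},\qquad
 \kappa=\delta+\sum_{\xi\ \mathrm{flat}}n_\xi-\sum_{\eta\ \mathrm{rising}}n_\eta ,
\]
where $\delta$ counts the differing signs inside these intervals.

We compute $\kappa$ column by column. A matched pair of runs contributes $0$ if both pass on the same side of $z_x$, or if both end there. The other contributions are as follows.
\[
\begin{array}{c|ccc}
 &z_x\ \text{strictly between}&z_x\ \text{rising joint}&z_x\ \text{flat joint}\\ \hline
x<0&2&1&0\\
x>0&0&0&-1
\end{array}
\]
Column $0$ is crossed by $c-1$ flat steps. It is crossed by $c$ rising steps if it is a flat joint, and by $c-1$ otherwise. So it contributes $-1$ if it is a flat joint, and $0$ otherwise. Compared with the double sum in \eqref{eq:e}, each of the $m-c$ flat joints contributes one less, and the rest agrees. Hence
\[
 \kappa=e(\lambda)-(c-1)-(m-c)=e(\lambda)-(m-1).
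\]
The first assertion now follows from Lemma \ref{lem:Koszul}. If $\lambda^+$ is defined, then $0$ is a flat joint and $e(\lambda^+)>e(\lambda)$ by \eqref{eq:e}. So the second assertion is empty in this case.

\emph{Step 3. The case $x_0>0$.}
No flat step has a vertex in column $0$. Hence $\lambda^+$ is defined. The pair $(\sigma_1,\lambda^+)$ has the same parameter, its value of $x_0$ is smaller by one, and the ordering of $\Pi$ is inward for it too. By induction and Lemma \ref{lem:Koszul}, the first assertion is equivalent to
\begin{equation}\label{eq:goal}
 P(\Phi_1)=t^{e(\lambda^+)-e(\lambda)}P(\Phi_0).
\end{equation}
We have $h(X_b)<h(z_0)<h(X_{b+1})$ for some $1\leq b\leq c$. By \eqref{eq:e}, the exponent is $0$, $1$ or $2$ according as $z_0$ is above, on or below $Y_b$.

The paths $\theta_0$ and $\theta_1$ pass just above and just below $z_0$. Let $\theta'$ and $\theta''$ be the two parts in Proposition \ref{prop:tri}. Write $Q=Q_+\times Q_-$, where $Q_+$ contains the steps higher than $z_0$. By \eqref{eq:flat} and Lemma \ref{lem:comm}, the factors of $Q_+$ commute with those of $Q_-$ and with $\cL(\theta')$. Likewise the factors of $Q_-$ commute with $\cL(\theta'')$. We put $A=Q_-\times\cL(\theta')$ and $B=Q_+\times\cL(\theta'')$. Then Proposition \ref{prop:tri} gives triangles
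\[
 \Phi_1\xrightarrow{\cN}\Phi_0\to(A\times B)^\circ\to,\qquad
 \Phi_0[-2]\to\Phi_1\to(B\times A)^\circ[-1]\to .
\]
The staircase from $z_{x_0-d}$ to $z_{u_b}$ consists of the steps of $Q_-$ and some rising steps. So the vector $(\mathrm{rank}/r,\ \mathrm{degree})$ of $A$ is $z_0-z_{u_b}$ plus a multiple of $(d',a')$. Hence the slope of $A$ is larger than, equal to or smaller than that of $B$ according as $z_0$ is above, on or below $Y_b$.

If $z_0$ is below $Y_b$, then $\Phi_1\simeq\Phi_0[-2]$ by (E1). If $z_0$ is above $Y_b$, then $\cN\colon\Phi_1\to\Phi_0$ is an isomorphism by (E1). In both cases \eqref{eq:goal} holds. In the latter case, $\cN\colon K_{\sigma_1,\lambda^+}\to K_{\sigma,\lambda}$ is then a non-zero map between irreducible representations in the same degree. This gives the second assertion.

Finally, let $z_0$ lie on $Y_b$. Then $(A\times B)^\circ=A^\circ\times B^\circ$ by (E2). The parameter of $A$ is the sum of those of the rising steps before $z_0$, and that of $B$ is the sum over the other rising steps. The only joint between these two sets is $0$. By \eqref{eq:ses}, each cohomology group of $A^\circ\times B^\circ$ has as many constituents with sign $+$ at $0$ as with sign $-$. By Lemma \ref{lem:supp}, the constituents of $\Phi_0$ have sign $+$ and those of $\Phi_1$ have sign $-$. So the first triangle gives exact sequences
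\[
 0\to H^j(\Phi_0)\to H^j(A^\circ\times B^\circ)\to H^{j+1}(\Phi_1)\to0
\]
whose outer terms have the same length. This is \eqref{eq:goal}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmi:main}]
We first show that all $s(\rho)$ vanish. Fix $\sigma$ and $N$, and put $n=rN$. The pair $(\sigma,(N))$ is admissible for every $k\geq0$, and $e((N))=0$. Let $S(k)$ be its integer $S$, so that $S'=S(k+1)$. By Proposition \ref{prop:key} and Lemma \ref{lem:van}, we have $S(k+1)-S(k)\geq-1$. By Proposition \ref{prop:straight}, $S(k)$ is even, $S(0)=0$ and $S(k+n)=S(k)$. So $S(k)$ is non-decreasing and periodic, hence zero. Taking $k$ prime to $N$ and varying $\sigma$, we get $s(\rho)=0$ for every $\rho$.

Now Lemma \ref{lem:supp} and Proposition \ref{prop:key} give
\begin{equation}\label{eq:split}
 \cC\simeq\bigoplus_{(\sigma,\lambda)}\sigma\otimes(\pi_{\sigma,\lambda}^\vee\boxtimes\pi'_{\sigma,\lambda})[-e(\lambda)].
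\end{equation}
The unipotent part of Frobenius acts on each irreducible representation $H^{e(\lambda)}(K_{\sigma,\lambda})$, so it is trivial by Schur's lemma. The operator $\cN$ maps $K(\varphi,\sigma(-1))$ to $K(\varphi,\sigma)$. If both are non-zero, their partitions are $\lambda^+$ and $\lambda$. The map on cohomology is zero if the degrees differ, and is an isomorphism otherwise by Proposition \ref{prop:key}.
\end{proof}

\section{Kottwitz conjecture}\label{sec:Kot}

\begin{proof}[Proof of Theorem \ref{thmi:RHom}]
Let $\varpi$ act on $\pi$ by $\omega$. Then $\cR(\pi^\vee)$ is the smooth dual of $\cC\otimes\pi$. By \eqref{eq:split}, it is the sum of the complexes
\[
 \RHom(\pi,\pi_{\sigma,\lambda})\otimes\pi'^\vee_{\sigma,\lambda}\otimes\sigma^\vee[e(\lambda)],
\]
where $\RHom$ is taken with the action of $\varpi$ fixed. A term vanishes unless $\pi$ has parameter $\varphi_{\sigma,\lambda}$. In that case we apply Lemma \ref{lem:Ext}.
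\end{proof}

\begin{proof}[Proof of Theorem \ref{thmi:Kot}]
Replacing $\phi$ by its dual, we compare $(T\pi)^\circ$ with $\pi'\boxtimes\phi$. The pairs in Theorem \ref{thmi:RHom} are the $N$ hooks, and $\sigma$ runs once through the constituents of $\phi$. The hook $\lambda$ with leg $b$ contributes $\pi'_{\sigma,\lambda}\boxtimes\sigma$ to $(T\pi)^\circ$ in degree
\begin{equation}\label{eq:hook}
 e(\lambda)-\delta(\pi,\pi_{\sigma,\lambda})=\sum_{i=1}^bf(i)-\lfloor b/d\rfloor .
\end{equation}

(1) If $\gcd(N,k+1)>1$, then $\pi'_{\sigma,(1^N)}$ has a sign $-$. So it differs from $\pi'$, and no other term has the same $\sigma$. Hence the formula fails. If $\gcd(N,k+1)=1$, then all $\pi'_{\sigma,\lambda}$ are equal to $\pi'$. For $0<i<N$, the integer $f(i)$ is then odd exactly when $d$ divides $i$. So \eqref{eq:hook} is even, and the formula holds.

(2) Suppose that the isomorphism holds. Since $\pi'\boxtimes\phi$ is indecomposable, the cohomology lies in one degree. We have $f(i)+f(N-i)=2$ for $0<i<N$. So \eqref{eq:hook} is $0$ for $b=0$ and $N-m$ for $b=N-1$. Hence $m=N$, that is, $N$ divides $k$.

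Conversely, let $N$ divide $k$. Then all terms lie in degree $0$ and involve $\pi'$. By Proposition \ref{prop:straight}, $\pi=\cL(\gamma)$ for a path $\gamma$ just above a segment of integral slope. The paths of $E_x\pi$ and $E_{x+1}\pi$ pass on the two sides of the lattice point one unit above this segment. That point lies above the chord joining their ends. By Proposition \ref{prop:tri} and (E1), all the maps $\cN\colon(E_{x+1}\pi)^\circ\to(E_x\pi)^\circ$ between consecutive constituents are isomorphisms. Therefore $(T\pi)^\circ\simeq\pi'\boxtimes\phi$.
\end{proof}

\end{document}
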